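\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks, allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
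\DeclareMathOperator{\grad}{grad}

\title{The Inverse Square Law for Finite Energy\\ Yang--Mills--Higgs Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the inverse square law postulated by Goddard, Nuyts, and Olive: a finite energy solution of the Yang--Mills--Higgs equations on $\IR^3$ has quadratically decaying curvature and converges at infinity to a unique Dirac monopole. The compact gauge group and the Higgs representation are arbitrary. The potential may be any nonnegative invariant quartic or, if the Higgs field is bounded, any nonnegative smooth invariant function. We find the sharp error term for nondegenerate vacua, and we extend the decay and convergence to all asymptotically conical ends.
\end{abstract}

\section{Introduction}\label{Intro}

Let $G$ be a compact Lie group with an invariant inner product on its Lie algebra $\fg$. Let $V$ be a finite dimensional orthogonal representation of $G$, and let $U:V\to[0,\infty)$ be smooth and invariant. Given a principal $G$-bundle $P$ over a Riemannian 3-manifold, a connection $A$ with curvature $F$ and covariant derivative $\nabla$, and a section $\Phi$ of $P\times_GV$, set
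$$\en:=\tfrac12|F|^2+\tfrac12|\nabla\Phi|^2+U(\Phi).$$
We call a smooth pair $(A,\Phi)$ a {\em finite energy solution} if $\en$ is integrable and the Euler--Lagrange equations
\begin{align}\label{YMH}
\nabla^*\nabla\Phi+U'(\Phi)=0,\qquad d_A^*F+\mu(\Phi,\nabla\Phi)=0
\end{align}
hold. Here $U'$ is the gradient of $U$, and $\langle\mu(u,w),\zeta\rangle:=\langle\zeta u,w\rangle$ for $\zeta\in\fg$. The monopoles of grand unified theories and the electroweak sphaleron are solutions of this kind.

Goddard, Nuyts, and Olive \cite{GNO} assumed that the magnetic field of such a solution on $\IR^3$ obeys an inverse square law. From this they deduced that it carries a charge $Q$ in the coweight lattice of the unbroken subgroup $H\subset G$. The classification of nonabelian monopoles by their charges rests on this assumption. So does the instability analysis of Brandt and Neri \cite{BN} and Coleman \cite{Col}; see the review \cite{ZHR}. Finite energy by itself suggests only $|F|=o(r^{-3/2})$, and when $H$ is nonabelian the equations at large radius remain nonlinear.

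The law has been proved in special cases. Jaffe and Taubes \cite[Chapter IV]{JT} treat $G=SU(2)$ with an adjoint Higgs field, broken to $U(1)$; see also \cite{Dos}. Fadel \cite{Fad} extends their results for $U=0$ to asymptotically conical 3-manifolds. For solutions of the second order equations, he obtains quadratic curvature decay and a limit at infinity when the link has positive Gaussian curvature. Cherkis and Stern \cite{CS}, removing the maximal symmetry breaking hypothesis of \cite{CLS}, treat unitary groups with arbitrary $H$. They require an adjoint Higgs field, $U=0$, and the first order Bogomolny equation. The recent decay estimates of Vieira \cite{Vie} concern $U=0$ in dimensions at least four, and take a small quadratic bound as a hypothesis.

The purpose of this paper is to derive the inverse square law from finite energy {\em for arbitrary $G$, $V$, and $U$}. Our one standing assumption is that
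\begin{align}\label{standing}
\text{$\Phi$ is bounded,}\quad\text{or}\quad \langle U'(u),u\rangle\geq-C(1+|u|^2)\ \text{ for all }u\in V.
\end{align}
The second alternative implies the first, and it holds for every nonnegative polynomial of degree at most four (Lemma \ref{bounded}). Thus \eqref{standing} is no restriction in a renormalizable theory.

To state the results we recall the Dirac monopoles. A {\em vacuum} is a zero $v$ of $U$. Let $H$ be its stabilizer, with Lie algebra $\fh$, and let
$$L:=\ker U''(v)\cap(\fg v)^\perp$$
be its space of massless scalars. We call $v$ {\em nondegenerate} if $L=0$. Let $Q\in\fh$ satisfy $\exp(2\pi Q)=1$. The homomorphism $e^{i\theta}\mapsto\exp(\theta Q)$ associates to the Hopf bundle a $G$-bundle $P_Q$ over $S^2$, with a connection $A_Q$ of curvature $\frac12Q\,d\Omega$, where $d\Omega$ is the area form. We pull these back to $\IR^3\setminus\{0\}$. Every vector of $V$ annihilated by $Q$ defines a parallel section.

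\begin{theorem}\label{thmA}
Let $(A,\Phi)$ be a finite energy solution outside a ball in $\IR^3$, satisfying \eqref{standing}. Then $\en=O(r^{-4})$. There exist a vacuum $v$, an element $Q\in\fh$ with $\exp(2\pi Q)=1$, a vector $\xi\in L$ with $Q\xi=0$, a number $\gamma>0$, and, at large radius, a $C^1$ isomorphism $P\cong P_Q$ under which
\begin{align*}
A&=A_Q+O(r^{-1}(\log r)^{-\gamma}),& F&=\tfrac12Q\,d\Omega+O(r^{-2}(\log r)^{-\gamma}),\\
\Phi&=v+\frac{\xi}{r}+O(r^{-1}(\log r)^{-\gamma}),& \nabla\Phi&=-\frac{\xi\,dr}{r^2}+O(r^{-2}(\log r)^{-\gamma}).
\end{align*}
The triple $(v,Q,\xi)$ is unique up to the action of $G$.
\end{theorem}

For a nondegenerate vacuum we obtain the optimal error term.

\begin{theorem}\label{thmB}
If the vacuum in Theorem \ref{thmA} is nondegenerate, then $\Phi-v$ and $\nabla\Phi$ decay exponentially, and
$$A=A_Q+O(r^{-2}),\qquad F=\tfrac12Q\,d\Omega+O(r^{-3}).$$
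\end{theorem}

This makes the Brandt--Neri--Coleman criterion unconditional. The Morse index below is that of the second variation of the energy on compactly supported variations.

\begin{corollary}\label{BNC}
If a solution as in Theorem \ref{thmB} has finite Morse index, then all eigenvalues of $\ad Q$ on $\fh\otimes\IC$ lie in $\{0,\pm i\}$.
\end{corollary}

\begin{remark}
The logarithm in Theorem \ref{thmA} cannot be replaced by a power of $r$. Take $G$ trivial, $V=\IR$, and $U=\frac14\Phi^4$. For radial $\Phi$, the function $h=r\Phi$ of $t=\log r$ solves $\ddot h-\dot h=h^3$. On a center manifold $\dot h=-h^3+O(h^5)$, which gives solutions with $\Phi\sim r^{-1}(2\log r)^{-1/2}$ (compare \cite{Ver}). The rates in Theorem \ref{thmB} are attained whenever $\fh\neq0$: take $\Phi=v$ and add to $A_Q$ an abelian dipole commuting with $Q$.
\end{remark}

An {\em asymptotically conical end} is $X=[R_0,\infty)\times\Sigma$, where $\Sigma$ is a closed connected oriented surface, with a metric $g$ satisfying
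$$|\nabla^k(g-g_0)|=O(r^{-k-\nu})\quad\text{for all }k\geq0,\qquad g_0=dr^2+r^2g_\Sigma,$$
for some $\nu>0$.

\begin{theorem}\label{thmC}
Let $(A,\Phi)$ be a finite energy solution on an asymptotically conical end, satisfying \eqref{standing}. Then $\en=O(r^{-4})$. There exist a vacuum $v$, an $H$-bundle $P_\infty\to\Sigma$ with a smooth Yang--Mills connection $A_\infty$, and a parallel section $\xi$ of $P_\infty\times_HL$ with the following property. At large radius $P$ is $C^1$ isomorphic to the pullback of $P_\infty\times_HG$, and the four expansions of Theorem \ref{thmA} hold with $A_\infty$ and $F_{A_\infty}$ in place of $A_Q$ and $\frac12Q\,d\Omega$.
\end{theorem}

In particular, the asymptotics of \cite{Fad} hold for every compact structure group and with no condition on the curvature of the link. Theorem \ref{thmA} follows from Theorem \ref{thmC}, so we work on a general end until the last section.

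The proof is built on the key idea of \cite{CS}. Let $T(R)$ denote the energy outside radius $R$. One would like to turn $T(R)$ into a boundary term by integrating $\Delta|\Phi|^2$, but that term is too large, because $\Phi$ does not decay. Cherkis and Stern replace $\Phi$ by spectral truncations, which do decay. The truncation creates errors involving only the off-diagonal curvature, and a Bochner formula makes these small. The result is a differential inequality for $RT(R)$.

Three changes are needed here. First, a Higgs field in a general representation has no spectrum. We truncate instead by keeping the massless part of its displacement from the limiting orbit of vacua. Second, without the Bogomolny equation the Higgs field does not control the curvature. We link the two by the stress-energy identity for dilations \cite{JT,Pri}. Third, that identity produces the combination $|\nabla\Phi|^2+4U$, so the truncation must reproduce $4U$ with exactly this coefficient. In Section \ref{sectrunc} we construct an invariant function $\Psi$ on a neighborhood of the orbit with
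$$-\Delta\Psi(\Phi)=|\nabla\Phi|^2+4U(\Phi)+\text{negligible terms}.$$
The construction uses nothing about $U$ beyond its smoothness, invariance, and sign.

Once quadratic decay is known, we eliminate the massive fields. What remains is a scale invariant theory with gauge group $H$ and a quartic potential. It is analytic even when $U$ is not, so Simon's method \cite{Sim} gives convergence. That method was applied to tangent cones of Yang--Mills connections in \cite{Yang}.

\section{Yang--Mills--Higgs fields on a conical end}

We may assume $\nu\leq1$. Write $X_R:=\{r\geq R\}$ and $\Sigma_R:=\{r=R\}$, let $n$ be the unit normal of $\Sigma_R$ pointing toward infinity, and let $\Delta=d^*d$. Set
$$T(R):=\int_{X_R}\en\,dv,\qquad J:=\mu(\Phi,\nabla\Phi).$$
Constants may depend on the solution, but not on the radius. All statements are understood to hold at sufficiently large radius.

We use two standard local estimates.

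\begin{lemma}\label{local}
There is $c>0$ such that the following hold on each ball $\mathbb B$ with center $p$ and radius $\ell\in[1,c\,r(p)]$, with $C$ depending on $\Lambda$.
\begin{enumerate}
\item[(a)] If $f\geq0$, $\Delta f\leq qf$, and $\ell\int_{\mathbb B}q^2dv\leq\Lambda$, then $f(p)\leq C\ell^{-3}\int_{\mathbb B}f\,dv$.
\item[(b)] If $|F|\leq\Lambda\ell^{-2}$ on $\mathbb B$, then every tensor $f$ with values in an associated bundle satisfies $\ell|\nabla f|(p)\leq C\sup_{\mathbb B}(|f|+\ell^2|\nabla^*\nabla f|)$.
\end{enumerate}
\end{lemma}

After rescaling, (a) is Moser iteration with a potential in $L^2$, which is admissible since $2>\frac32$ \cite[Theorem 4.1]{HL}. For (b), Uhlenbeck's theorem \cite{Uhl} gives, on a ball of definite size, a Coulomb gauge in which the connection form is bounded in $W^{1,4}$. The interior $W^{2,4}$ estimate then bounds $\nabla f$.

\begin{lemma}\label{sobolev}
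If $f$ is locally Lipschitz and $df\in L^2(X_R)$, then there is a constant $f_\infty$ with $\|f-f_\infty\|_{L^6(X_R)}\leq C\|df\|_{L^2(X_R)}$.
\end{lemma}
\begin{proof}
Let $f_j$ be the mean of $f$ on the shell $\mathcal A_j=\{2^jR\leq r\leq2^{j+2}R\}$, and let $d_j=\|df\|_{L^2(\mathcal A_j)}$. The scale invariant Sobolev--Poincar\'e inequality gives $\|f-f_j\|_{L^6(\mathcal A_j)}\leq Cd_j$. Hence $|f_j-f_{j+1}|\leq C(2^jR)^{-1/2}(d_j+d_{j+1})$. So the $f_j$ have a limit $f_\infty$, and $\|f-f_\infty\|_{L^6(\mathcal A_j)}\leq C\sum_{k\geq j}2^{(j-k)/2}d_k$. The $\ell^2$ norm of the right side, and so its $\ell^6$ norm, is at most $C\|df\|_{L^2(X_R)}$.
\end{proof}

\begin{lemma}\label{bounded}
The second alternative in \eqref{standing} implies the first. It holds when $U\geq0$ is a polynomial of degree at most four.
\end{lemma}
\begin{proof}
The function $f=(1+|\Phi|^2)^{1/2}$ satisfies $\Delta f\leq-f^{-1}\langle U'(\Phi),\Phi\rangle\leq Cf$. By Lemma \ref{sobolev} its integrals over unit balls are bounded, so Lemma \ref{local}(a) bounds $f$.

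Write a polynomial $U$ as a sum of homogeneous terms $U_k$. Then $U\geq0$ implies $U_4\geq0$ and $U_4+U_3\geq-C(1+|u|^2)$. Therefore $4U_4+3U_3\geq-3C(1+|u|^2)$, and the claim follows from $\langle U',u\rangle=\sum kU_k$.
\end{proof}

We also need Glaeser's inequality \cite{Gla} and its second order companion. If $h\geq0$ is smooth on an open subset of a Euclidean space, then on compact subsets
\begin{align}\label{glaeser}
|h'|\leq C\sqrt h,\qquad h''\geq-C\sqrt h.
\end{align}
Indeed, for a unit vector $w$ and small $s>0$, Taylor's theorem gives $s|h'(w)|\leq h+Cs^2$ and $0\leq2h+s^2h''(w,w)+Cs^4$. Take $s$ to be a small multiple of $h^{1/2}$ in the first inequality and of $h^{1/4}$ in the second, letting $s\to0$ where $h=0$. The constants depend only on a $C^4$ bound for $h$ and the distance to the boundary.

For $u\in V$, define the symmetric {\em mass matrix} $K(u)$ on $\fg\oplus V$ by
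$$K(u)(\zeta,w):=\big(\mu(u,\zeta u),\ U''(u)w+\mu(u,w)u\big).$$
Equations \eqref{YMH} and the Bianchi identity give
$$(d_Ad_A^*+d_A^*d_A)F=-d_AJ,\qquad (d_Ad_A^*+d_A^*d_A)d_A\Phi=-U''(\Phi)\nabla\Phi+d_A^*(F\Phi).$$
Moreover $d_AJ=\mu(\Phi,F\Phi)+O(|\nabla\Phi|^2)$ and $d_A^*(F\Phi)=-J\Phi+O(|F||\nabla\Phi|)$. The Riemann curvature is $O(r^{-2})$. By the Weitzenb\"ock formulas, the pair $Y:=(F,\nabla\Phi)$ therefore satisfies
\begin{align}\label{Yeq}
\nabla^*\nabla Y+K(\Phi)Y=O\big((|Y|+r^{-2})|Y|\big),
\end{align}
and the second component of the right side is $O((|F|+r^{-2})|\nabla\Phi|)$. Pair \eqref{Yeq} with $Y$ and add the identity $\Delta U(\Phi)=-|U'|^2-U''(\nabla\Phi,\nabla\Phi)$ to get
\begin{align}\label{bochner}
\Delta\en+|F\Phi|^2+|J|^2+2U''(\nabla\Phi,\nabla\Phi)+|U'|^2\leq C(\en^{1/2}+r^{-2})\en.
\end{align}
By \eqref{glaeser}, $U''(\Phi)\geq-C\en^{1/2}$. Hence, whatever the potential,
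\begin{align}\label{scaleinv}
\Delta\en\leq C(\en^{1/2}+r^{-2})\en.
\end{align}
Since $\en^{1/2}\in L^2$, Lemma \ref{local}(a) with $\ell=1$ yields
\begin{align}\label{unit}
\en\leq CT(r-2).
\end{align}
In particular $\en\to0$ at infinity.

\section{The limit of \texorpdfstring{$\Phi$}{Phi}}

To define a truncation, we must first know that $\Phi$ approaches a single orbit.

\begin{proposition}\label{orbit}
There is an orbit $\cO\subset V$ of vacua such that $\rho:=\dist(\Phi,\cO)$ tends to zero at infinity. Moreover,
\begin{gather}
\|\rho\|_{L^6(X_R)}\leq CT(R)^{1/2},\qquad \rho\leq CT(r-4)^{1/2},\label{rho}\\
\int_{\Sigma_R}\rho^2d\sigma\leq(1+CR^{-\nu})R\int_{X_R}|\nabla\Phi|^2dv.\label{hardy}
\end{gather}
\end{proposition}
\begin{proof}
Since $\Phi$ is bounded, the orbits of $\Phi(p_j)$ converge to an orbit $\cO$ along some sequence $p_j\to\infty$. By \eqref{unit}, $U$ vanishes on $\cO$. We have $|d\rho|\leq|\nabla\Phi|$, so $\rho$ is Lipschitz, and $\rho-\rho_\infty\in L^6$ by Lemma \ref{sobolev}. Thus $\rho\to\rho_\infty$ uniformly, and the sequence $p_j$ shows that $\rho_\infty=0$. This proves the first estimate in \eqref{rho}. The second follows from the first and \eqref{unit}, applied on a unit ball. Along each ray, the Cauchy--Schwarz inequality gives $\rho(R)^2\leq R^{-1}\int_R^\infty|\p_r\rho|^2r^2dr$. Integrating over $\Sigma$ gives \eqref{hardy}.
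\end{proof}

Fix $v\in\cO$, with stabilizer $H$, and write $\fg=\fh\oplus\fm$ orthogonally. The Hessian $U''(v)$ is nonnegative and annihilates $\cT:=\fg v$. With $M$ denoting its range, we have an $H$-invariant orthogonal decomposition
$$V=\cT\oplus L\oplus M.$$
The matrix $K(v)$ is nonnegative, with kernel $\fh\oplus L$. Choose $m>0$ with $K(v)\geq m^2$ on $\fm\oplus\cT\oplus M$.

Let $\pi$ be the nearest point projection onto $\cO$, which is smooth and equivariant near $\cO$. At large radius, let $\Pi$ be the orthogonal projection onto the range of $K(\pi\Phi)$, and define the {\em massive part} of $Y$ by
$$Z:=\Pi Y.$$
It plays the role of the off-diagonal curvature in \cite{CS}. Set
$$\kappa(R):=R^{-\nu}+T(R/4)^{1/2}.$$
By \eqref{unit} and \eqref{rho}, $\en^{1/2}+\rho\leq C\kappa(R)$ on $X_{R/2}$.

\begin{lemma}\label{offdiag}
$\displaystyle\int_{X_R}(|Z|^2+|U'(\Phi)|^2)dv\leq C\kappa(R)T(R/2).$
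\end{lemma}
\begin{proof}
Comparing the coefficients at $\Phi$ with those at $\pi\Phi$, we have
$$|F\Phi|^2+|J|^2+2U''(\nabla\Phi,\nabla\Phi)\geq m^2|Z|^2-C\rho\,\en.$$
So \eqref{bochner} gives $\Delta\en+m^2|Z|^2+|U'|^2\leq C\kappa(R)\en$ on $X_{R/2}$. Integrate against a cutoff $\chi\geq0$ which equals $1$ for $R\leq r\leq R'$, is supported in $R/2\leq r\leq2R'$, and satisfies $|\Delta\chi|\leq Cr^{-2}$. Then let $R'\to\infty$.
\end{proof}

\section{Truncation of the Higgs field}\label{sectrunc}

Write points of the normal slice at $v$ as $v+\psi$, where $\psi=x+y$ is small, $x\in L$, and $y\in M$. By the slice theorem, a smooth $H$-invariant function of $\psi$ extends uniquely to a smooth $G$-invariant function near $\cO$.

Let $f$ be such a function. Its gradient at $v+\psi$ is orthogonal to $\zeta v+\zeta\psi$ for all $\zeta\in\fm$. Choosing $\zeta$ so that $\zeta v$ is the $\cT$-component $(f')^\cT$, we find
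\begin{align}\label{tangent}
|(f')^\cT|\leq C|\psi|(|f_x|+|f_y|).
\end{align}

Since $U_{yy}(v)>0$ and $U_{xy}(v)=0$, the equation $U_y=0$ defines a smooth $H$-equivariant function $y=\varphi(x)=O(|x|^2)$. Set
$$w(x):=U(v+x+\varphi(x)),\qquad\eta:=y-\varphi(x).$$
Taylor's theorem in $\eta$ gives
\begin{align}\label{valley}
U=w(x)+q_{x,\eta}(\eta,\eta),\qquad|\eta|\leq C|U_y|,
\end{align}
where $q$ is a smooth family of positive definite forms. In particular $0\leq w\leq U$. We have $w=O(|x|^3)$, and a nonnegative function of this order has no cubic term. Therefore
$$w=w_4+O(|x|^5),$$
where $w_4\geq0$ is an $H$-invariant homogeneous quartic, possibly zero.

\begin{lemma}\label{euler}
$|\langle w'(x),x\rangle-4w(x)|\leq C|x|^3\sqrt{w(x)}$.
\end{lemma}
\begin{proof}
For a unit vector $\hat x\in L$, the function $h(s)=s^{-4}w(s\hat x)$ is smooth and nonnegative near $s=0$, with bounds uniform in $\hat x$. At $x=s\hat x$ we have $\langle w'(x),x\rangle-4w(x)=s^5h'(s)$. Now apply \eqref{glaeser} to $h$.
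\end{proof}

We define the truncation $\Psi$ to be the invariant function given on the slice by
\begin{align}\label{Psi}
\Psi(v+x+y):=\tfrac12|x|^2+2\langle y,\varphi(x)\rangle.
\end{align}
The first term is the analog of the squared norm of the truncated Higgs field in \cite{CS}. Used alone, it would leave an error of size $|\psi|^2|U'|$ in \eqref{Psi2} below, which is too large for our estimates. The second term cancels this error.

\begin{proposition}\label{Psiprop}
Let $P_L$ be the orthogonal projection onto $L$. At $v+\psi$,
\begin{gather}
|\Psi'|\leq(1+C|\psi|)|\psi|,\qquad\Psi''=P_L+O(|\psi|),\label{Psi1}\\
\langle\Psi',U'\rangle=4U+O(|U'|^2+|\psi|^3\sqrt U).\label{Psi2}
\end{gather}
\end{proposition}
\begin{proof}
We have
$$\Psi_x=x+O(|x||y|),\qquad\Psi_y=2\varphi(x)=d\varphi_x(x)+O(|x|^3).$$
With \eqref{tangent}, this gives the bound on $\Psi'$. Since $\Psi'$ vanishes along $\cO$, the Hessian $\Psi''(v)$ annihilates $\cT$. On $L\oplus M$ it equals $P_L$. This proves \eqref{Psi1}.

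By \eqref{tangent}, the $\cT$-components contribute $O(|\psi|^3|U'|)$ to $\langle\Psi',U'\rangle$. By \eqref{valley}, $|y|\leq C(|U'|+|x|^2)$. Hence
$$\langle\Psi',U'\rangle=\langle x,U_x\rangle+\langle d\varphi_x(x),U_y\rangle+O(|U'|^2+|\psi|^3|U'|).$$
The first two terms on the right are the derivative of $U$ in the direction $x$ with $\eta$ held fixed. By \eqref{valley} and Lemma \ref{euler}, their sum is
$$\langle w'(x),x\rangle+O(|\eta|^2)=4U+O(|\eta|^2+|x|^3\sqrt U).$$
Finally, $|\eta|\leq C|U'|$, and $|U'|\leq C\sqrt U$ by \eqref{glaeser}.
\end{proof}

The first equation in \eqref{YMH} gives $-\Delta\Psi(\Phi)=\Psi''(\nabla\Phi,\nabla\Phi)+\langle\Psi',U'\rangle$. The component of $\nabla\Phi$ orthogonal to $L$ is part of $Z$. So Proposition \ref{Psiprop} yields
\begin{align}\label{trunclap}
-\Delta\Psi(\Phi)=|\nabla\Phi|^2+4U(\Phi)+O\big(|Z|^2+|U'|^2+\rho\,\en+\rho^3\en^{1/2}\big).
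\end{align}
By \eqref{rho}, $\int_{X_R}\rho^3\en^{1/2}dv\leq CT(R)^2$. Together with Lemma \ref{offdiag}, this shows that {\em the error term in \eqref{trunclap} has $L^1(X_R)$ norm at most $C\kappa(R)T(R/2)$.}

\section{Energy decay}

Set
$$T^\Phi(R):=\int_{X_R}|\nabla\Phi|^2dv,\quad T^U(R):=\int_{X_R}U(\Phi)dv,\quad\Gamma(R):=R\int_{\Sigma_R}\frac{|\nabla_n\Phi|^2}{|dr|}d\sigma.$$
Since $\en$ is integrable, there is a sequence $R_j\to\infty$ with $R_j\int_{\Sigma_{R_j}}\en\,d\sigma\to0$. We take all boundary terms at infinity along this sequence.

\begin{proposition}\label{ode}
$\dfrac{d}{dR}(RT(R))\leq C\kappa(R)T(R/2)$.
\end{proposition}
\begin{proof}
By \eqref{Psi1} and \eqref{hardy},
$$\int_{\Sigma_R}|\p_n\Psi(\Phi)|d\sigma\leq(1+C\kappa(R))\,T^\Phi(R)^{1/2}\Gamma(R)^{1/2}.$$
The right side tends to zero along $R_j$. Integrating \eqref{trunclap} over $X_R$ therefore gives
$$T^\Phi+4T^U\leq\tfrac12T^\Phi+\tfrac12\Gamma+C\kappa(R)T(R/2),$$
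that is,
\begin{align}\label{higgsineq}
T^\Phi+8T^U\leq\Gamma+C\kappa(R)T(R/2).
\end{align}

Next consider the stress-energy tensor
$$S(a,b):=\langle\iota_aF,\iota_bF\rangle+\langle\nabla_a\Phi,\nabla_b\Phi\rangle-\en\,g(a,b).$$
It is divergence free by \eqref{YMH}, and
$$\tr S=2|F|^2+|\nabla\Phi|^2-3\en=\en-|\nabla\Phi|^2-4U.$$
The vector field $\cX=r|dr|^{-1}n$ satisfies $\nabla\cX=\mathrm{Id}+O(r^{-\nu})$. Apply the divergence theorem to $S(\cX,\cdot)$ on $X_R$. The coarea formula gives $T'(R)=-\int_{\Sigma_R}\en|dr|^{-1}d\sigma$, so
$$T-T^\Phi-4T^U+O(R^{-\nu}T)=-R\int_{\Sigma_R}\frac{S(n,n)}{|dr|}d\sigma\leq-RT'-\Gamma.$$
Thus $(RT)'\leq T^\Phi+4T^U-\Gamma+CR^{-\nu}T$, and \eqref{higgsineq} completes the proof.
\end{proof}

\begin{theorem}\label{decay}
$T(R)=O(R^{-1})$, $\en=O(r^{-4})$, and $\rho=O(r^{-1})$.
\end{theorem}
\begin{proof}
Fix $R_1$ large, and let $f(R)$ be the supremum of $sT(s)$ over $R_1/2\leq s\leq R$. Proposition \ref{ode} gives $f(R)\leq f(R_1)+C\int_{R_1}^R\kappa(s)f(s)s^{-1}ds$. By Gronwall's inequality,
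\begin{align}\label{gronwall}
RT(R)\leq f(R_1)\exp\Big(C\int_{R_1}^R\kappa(s)\frac{ds}{s}\Big).
\end{align}
Since $\kappa\to0$, this implies $T(R)=O(R^{-1/2})$. Then $\kappa(s)=O(s^{-\nu}+s^{-1/4})$, the integral in \eqref{gronwall} is bounded, and $T(R)=O(R^{-1})$.

On the ball of radius $\ell=c\,r(p)$ about $p$, the coefficient $q=C(\en^{1/2}+r^{-2})$ in \eqref{scaleinv} now satisfies $\ell\int q^2dv\leq C$. Lemma \ref{local}(a) gives $\en=O(r^{-4})$. Integrating $|d\rho|\leq|\nabla\Phi|$ along rays gives $\rho=O(r^{-1})$.
\end{proof}

\section{Massive fields}\label{secmass}

In this section we show that the massive fields drop out at leading order.

\begin{lemma}\label{Zdecay}
$|Z|+|\nabla Z|=O(r^{-3})$.
\end{lemma}
\begin{proof}
By \eqref{Yeq} and Lemma \ref{local}(b) with $\ell=1$, we have $\nabla Y=O(r^{-2})$. The projection $\Pi$ is a smooth equivariant function of $\Phi$. So $\nabla\Pi=O(r^{-2})$ and $\nabla^*\nabla\Pi=O(|\nabla\Phi|^2+|U'|)=O(r^{-2})$. Since $K(\Phi)=K(\pi\Phi)+O(r^{-1})$, applying $\Pi$ to \eqref{Yeq} gives
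\begin{align}\label{Zeq}
\nabla^*\nabla Z+K(\pi\Phi)Z=O(r^{-3}).
\end{align}
By Kato's inequality, $(\Delta+m^2)|Z|\leq Cr^{-3}$ weakly. We have $\Delta r^{-3}=O(r^{-5})$, and $Z\to0$ at infinity. The maximum principle therefore bounds $|Z|$ by a large multiple of $r^{-3}$. Now \eqref{Zeq} and Lemma \ref{local}(b) bound $\nabla Z$.
\end{proof}

The section $\pi\Phi$ of $P\times_G\cO$ reduces $P$ to an $H$-bundle $P_H$, on which $\pi\Phi=v$. On $P_H$ write
$$A=B+W,\qquad\Phi=v+\psi=v+x+y,$$
where $B$ is an $H$-connection and $W$ is an $\fm$-valued one-form. Let $\mu_\fh$ be the $\fh$-component of $\mu$.

\begin{proposition}\label{reduced}
We have
\begin{align}\label{compare}
A-B,\quad F-F_B,\quad\nabla\Phi-\nabla^Bx\quad\text{are }O(r^{-3}),\qquad y=O(r^{-2}),
\end{align}
and
\begin{align}\label{redeq}
d_B^*F_B+\mu_\fh(x,\nabla^Bx)=O(r^{-4}),\qquad\nabla^{B*}\nabla^Bx+w_4'(x)=O(r^{-4}).
\end{align}
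\end{proposition}
\begin{proof}
We have $\nabla\Phi=\nabla^B\psi+Wv+W\psi$, and $\nabla^B\psi$ takes values in $L\oplus M$. The map $\zeta\mapsto\zeta v+(\zeta\psi)^\cT$ from $\fm$ to $\cT$ is invertible for small $\psi$. Hence
\begin{align}\label{Wformula}
W=\Lambda(\psi)(\nabla\Phi)^\cT,\qquad\nabla^By=(\nabla\Phi)^M-(W\psi)^M,
\end{align}
with $\Lambda$ smooth and $H$-equivariant. Theorem \ref{decay} gives $\psi=O(r^{-1})$ and $\nabla^B\psi=O(r^{-2})$. By Lemma \ref{Zdecay} and \eqref{Wformula}, each of $W$, $\nabla^BW$, $\nabla^By$, and $\nabla^B\nabla^By$ is $O(r^{-3})$. Since $F=F_B+d_BW+\frac12[W\wedge W]$, the first three estimates in \eqref{compare} follow.

Expanding the Higgs equation gives
$$-U'(\Phi)=\nabla^{B*}\nabla^B\psi+(d_B^*W)v+O(r^{-4}).$$
The $M$-component shows that $U_y=O(r^{-3})$. Hence $\eta=O(r^{-3})$ and $y=O(r^{-2})$. Since $U_{xy}=O(|\psi|)$,
$$U_x=w'(x)+O(|\psi||\eta|)=w_4'(x)+O(r^{-4}).$$
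The $L$-component is thus the second equation in \eqref{redeq}.

For the first equation, note that $F^\fh=F_B+\frac12[W\wedge W]^\fh$. Therefore
\begin{align}\label{hcomp}
(d_A^*F)^\fh=d_B^*F_B+O(|W||F|+|W||\nabla^BW|).
\end{align}
For $\zeta\in\fh$ we have $\zeta v=0$ and $\zeta\psi\perp Wv$. So $\langle J,\zeta\rangle=\langle\zeta\psi,\nabla^B\psi+W\psi\rangle$, which gives $J^\fh=\mu_\fh(x,\nabla^Bx)+O(r^{-5})$.
\end{proof}

\section{Convergence on the link}\label{secconv}

Set $t=\log r$ and $\xi=rx$, and denote $t$-derivatives by dots. Use $B$-parallel transport along $\p_r$ to identify $P_H$ with the pullback of a bundle $P_\infty\to\Sigma$. Then $z(t):=(B(t),\xi(t))$ is a path of pairs on $\Sigma$. In this section pointwise norms refer to $dt^2+g_\Sigma$, and $\|\cdot\|$ is the norm of $L^2(\Sigma)$. Define
$$\cE(B,\xi):=\int_\Sigma\Big(\tfrac12|F_B|^2+\tfrac12|\nabla^B\xi|^2+w_4(\xi)\Big)d\sigma,$$
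and let $\grad\cE$ be its $L^2$ gradient.

Rescale a shell $R\leq r\leq CR$ to unit size, multiplying $x$ by $R$. By Theorem \ref{decay} and Proposition \ref{reduced}, the rescaled fields $F_B$, $x$, $\nabla^Bx$, $d_B^*F_B$, and $\nabla^{B*}\nabla^Bx$ are uniformly bounded. In local Uhlenbeck gauges, elliptic regularity then bounds $B$ and $x$ in $W^{2,p}$ for every $p<\infty$. Consequently,
\begin{align}\label{slab}
\begin{gathered}
\dot z,\ F_{B(t)},\ \xi,\ \nabla^{B(t)}\xi\ \text{ are bounded, and their first covariant}\\
\text{derivatives are bounded in }L^p([t,t+1]\times\Sigma),\text{ uniformly in }t.
\end{gathered}
\end{align}
In particular the norms of these fields are uniformly bounded in $C^{1/2}$.

For the metric $g_0$, the left sides of \eqref{redeq} are the Euler--Lagrange expressions of
$$\int e^{-t}\Big(\tfrac12\|\dot B\|^2+\tfrac12\|\dot\xi-\xi\|^2+\cE(B,\xi)\Big)dt,$$
together with the constraint obtained by varying the $dt$-component of $B$. By \eqref{slab}, replacing $g$ with $g_0$ changes the rescaled equations by $O(e^{-\nu t})$ in $L^2([t,t+1]\times\Sigma)$. So \eqref{redeq} becomes
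\begin{align}\label{cyl}
\ddot z-\dot z=\grad\cE(z)+f,\qquad d_{B(t)}^*\dot B=\mu_\fh(\xi,\dot\xi)+f_0,
\end{align}
where $\int_t^{t+1}(\|f\|^2+\|f_0\|^2)\leq Ce^{-2\nu t}$.

\begin{lemma}\label{critical}
Let $(B,\xi)\in W^{1,2}$ be a critical point of $\cE$. Then $\xi$ is parallel, $B$ is Yang--Mills, and the pair becomes smooth after a $W^{2,2}$ gauge transformation.
\end{lemma}
\begin{proof}
Varying in the direction $(0,\xi)$ gives $\|\nabla^B\xi\|^2+4\int_\Sigma w_4(\xi)=0$. Since $w_4\geq0$, $\xi$ is parallel. The equation for $B$ is then the weak Yang--Mills equation, whose $W^{1,2}$ solutions on a surface are gauge equivalent to smooth ones \cite[Theorem 9.4]{Weh}.
\end{proof}

We use the \L ojasiewicz--Simon inequality in the following form \cite[Theorem 1]{FM}. Let $\cE$ be an analytic function on a Hilbert space, with a critical point $z_*$ at which the Hessian is Fredholm of index zero. Then there is $\theta\in[\frac12,1)$ such that $|\cE(z)-\cE(z_*)|^\theta\leq C\|d\cE(z)\|_*$ near $z_*$, where $\|\cdot\|_*$ is the dual norm.

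\begin{lemma}\label{LS}
Given $\Lambda$ and $\cE_\infty$, there exist $\theta\in(\frac12,1)$ and $C,\delta>0$ with the following property. If a smooth pair $z=(B,\xi)$ on $P_\infty$ satisfies $|F_B|+|\xi|+|\nabla^B\xi|\leq\Lambda$ and $\|\grad\cE(z)\|+|\cE(z)-\cE_\infty|\leq\delta$, then
$$|\cE(z)-\cE_\infty|^\theta\leq C\|\grad\cE(z)\|.$$
\end{lemma}
\begin{proof}
Otherwise there are such pairs $z_j$ with $\cE(z_j)\to\cE_\infty$ and
\begin{align}\label{contra}
|\cE(z_j)-\cE_\infty|^{1-1/j}>j\|\grad\cE(z_j)\|.
\end{align}
By Uhlenbeck compactness \cite{Uhl}, after passing to a subsequence and changing gauge, $z_j$ converges uniformly and weakly in $W^{1,4}$. The limit $z_*=(B_*,\xi_*)$ is critical, and by Lemma \ref{critical} we may take it to be smooth. By the local slice theorem \cite[Theorem 8.1]{Weh}, we may also assume that $d_{B_*}^*(B_j-B_*)=0$. Pairing $\grad\cE(z_j)-\grad\cE(z_*)$ with $z_j-z_*$ gives
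$$\|d_{B_*}(B_j-B_*)\|^2+\|\nabla^{B_*}(\xi_j-\xi_*)\|^2\to0,$$
since each remaining term has a factor which tends uniformly to zero. So $z_j\to z_*$ in $W^{1,2}$, and $\cE(z_*)=\cE_\infty$.

On the Hilbert space of $W^{1,2}$ pairs with $d_{B_*}^*(B-B_*)=0$, the function $\cE$ is a continuous polynomial. Its Hessian at $z_*$ is the sum of a coercive form and a compact form, so it is Fredholm of index zero. Also $\|d\cE\|_*\leq C\|\grad\cE\|$. The \L ojasiewicz--Simon inequality now contradicts \eqref{contra} for large $j$.
\end{proof}

\begin{proposition}\label{length}
For some $\gamma>0$,
$$\varepsilon(t):=\int_t^\infty\big(\|\dot z\|_{C^0(\Sigma)}+\|\nabla^{B(\tau)}\dot z\|\big)d\tau=O(t^{-\gamma}).$$
\end{proposition}
\begin{proof}
The function $\cE(z)-\frac12\|\dot z\|^2$ is bounded. By \eqref{cyl}, its derivative is $-\|\dot z\|^2-\langle f,\dot z\rangle$, and the second term is integrable. Hence this function has a limit $\cE_\infty$, and
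\begin{align}\label{D}
D(t):=\int_t^\infty\|\dot z\|^2d\tau\leq\cE(z(t))-\cE_\infty+C\int_t^\infty\|f\|d\tau.
\end{align}
For large integers $k$, set $\delta_k^2:=D(k-1)-D(k+2)+e^{-2\nu k}$.

By \eqref{slab}, the Hessian of $\cE$ satisfies
$$\cE''(\dot z,\dot z)\geq\|d_B\dot B\|^2+\tfrac12\|\nabla^B\dot\xi\|^2-C\|\dot z\|^2.$$
The second equation in \eqref{cyl} controls $d_B^*\dot B$. The Weitzenb\"ock formula on $\Sigma$ therefore gives $\cE''(\dot z,\dot z)\geq\frac12\|\nabla^B\dot z\|^2-C\|\dot z\|^2-C\|f_0\|^2$. The first equation in \eqref{cyl} gives
$$\frac{d}{dt}\langle\grad\cE,\dot z\rangle=\cE''(\dot z,\dot z)+\|\grad\cE\|^2+\langle\grad\cE,\dot z+f\rangle.$$
Multiply by $\chi(t)^2$, where $\chi=1$ on $[k,k+1]$ and $\chi$ is supported in $[k-1,k+2]$. Integrating by parts and using the Cauchy--Schwarz inequality, we get
\begin{align}\label{cacc}
\int_k^{k+1}\big(\|\grad\cE\|^2+\|\nabla^B\dot z\|^2+\|\dot z\|^2\big)dt\leq C\delta_k^2.
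\end{align}
Choose $t_k\in[k,k+1]$ at which the integrand is at most $C\delta_k^2$. Then $\cE(z(t_k))\to\cE_\infty$, so Lemma \ref{LS} applies to $z(t_k)$. With \eqref{D}, it gives $D(k+2)\leq C\delta_k^{1/\theta}+Ce^{-\nu k}$. Thus the decreasing sequence $d_k:=D(k)+e^{-\nu k}$ satisfies
$$d_{k+2}^{2\theta}\leq C(d_{k-1}-d_{k+2}).$$
It follows that $d_{k+2}^{1-2\theta}-d_{k-1}^{1-2\theta}$ has a positive lower bound. This is immediate if $d_{k+2}\leq\frac12d_{k-1}$, and otherwise it follows from the mean value theorem. Hence
\begin{align}\label{Drate}
d_k=O(k^{-1-\gamma_0}),\qquad\gamma_0:=\frac1{2\theta-1}-1>0.
\end{align}

A function $h$ on $\Sigma$ with bounded $C^{1/2}$ norm satisfies
\begin{align}\label{interp}
\sup|h|\leq C\|h\|_{L^q}^{q/(q+4)},
\end{align}
because $|h|\geq\frac12\sup|h|$ on a disc of radius comparable to $\sup|h|^2$. Apply this to $h=|\dot z|$, using Kato's inequality and the embedding $W^{1,2}(\Sigma)\subset L^q(\Sigma)$. By \eqref{cacc}, for each $\beta<1$ the contribution of $[k,k+1]$ to $\varepsilon$ is at most $C_\beta\delta_k^\beta$. By \eqref{Drate} and H\"older's inequality,
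$$\sum_{N\leq k<2N}\delta_k^\beta\leq CN^{1-\beta/2}N^{-(1+\gamma_0)\beta/2}=CN^{1-\beta-\beta\gamma_0/2}.$$
The exponent is negative for $\beta$ close to $1$. Summing over dyadic $N$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The bound on $\en$ is Theorem \ref{decay}. By Proposition \ref{length}, $z(t)$ converges uniformly to a limit $z_\infty=(B_\infty,\xi_\infty)$, at the rate $t^{-\gamma}$. In particular $B(t)$ stays bounded, so the covariant Sobolev norms are uniformly equivalent to fixed ones. The convergence therefore holds in $W^{1,2}(\Sigma)$ as well. Hence $F_{B(t)}$ and $\nabla^{B(t)}\xi$ converge in $L^2$ at the same rate. By \eqref{slab} and \eqref{interp}, they converge uniformly, with a smaller $\gamma$. The same interpolation on $[t,t+1]\times\Sigma$, together with \eqref{Drate}, gives $|\dot z|=O(t^{-\gamma})$ for some $\gamma>0$.

Since $\grad\cE(z(t_k))\to0$, the limit is a critical point. By Lemma \ref{critical}, $\xi_\infty$ is parallel, and a $W^{2,2}$ gauge transformation takes $B_\infty$ to a smooth Yang--Mills connection $A_\infty$. This transformation is $C^1$, because both connections are continuous. We apply it for all $t$, and we take $\xi_\infty$ as the section $\xi$ in the theorem. The four expansions follow from \eqref{compare} and the formulas
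$$F_B=F_{B(t)}+dt\wedge\dot B,\qquad\nabla^Bx=r^{-1}\big(\nabla^{B(t)}\xi+(\dot\xi-\xi)dt\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Every Yang--Mills $H$-connection on the round $S^2$ is induced from the Hopf connection by a homomorphism $U(1)\to H$ \cite{AB}. So $A_\infty=A_Q$ for some $Q\in\fh$ with $\exp(2\pi Q)=1$. The holonomy group of $A_Q$ is $\exp(\IR Q)$, so the parallel section $\xi$ corresponds to a vector of $L$ annihilated by $Q$. The orbit of $(v,Q,\xi)$ is unique because it is the limit of the orbits of
$$\big(\pi\Phi,\ 2r^2(\ast F)(\p_r),\ r(\Phi-\pi\Phi)\big).\qedhere$$
\end{proof}

\section{Nondegenerate vacua}

From now on $X$ is the exterior of a ball in $\IR^3$, and $L=0$. Then $K(v)\geq m^2$ on all of $V$. The second component of \eqref{Yeq} gives $\Delta|\nabla\Phi|+(m^2-o(1))|\nabla\Phi|\leq0$. Comparison with $e^{-cr}$, for $0<c<m$, shows that $\nabla\Phi$ decays exponentially. So does $\rho$, by integration along rays, and so does $\nabla\nabla\Phi$, by Lemma \ref{local}(b). It follows that $J$ and $\nabla J$ decay exponentially, as do $W$ and $\nabla^BW$ by \eqref{Wformula}. By \eqref{hcomp}, the errors in \eqref{cyl} now satisfy
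$$\|f(t)\|+\|f_0(t)\|\leq Ce^{-2t}.$$

It remains to estimate $a(t):=B(t)-A_Q$, where we view $A_Q$ as an $H$-connection on $S^2$. Write $d_Q$ and $\nabla^Q$ for its derivatives. The Hessian of $\cE$ at $A_Q$ is
$$\cL=d_Q^*d_Q+\cR,\qquad\langle\cR a,a\rangle=\langle F_{A_Q},[a\wedge a]\rangle,$$
and $\cR a$ is a constant multiple of $[Q,\ast a]$. The Weitzenb\"ock formula \cite{BL} reads
\begin{align}\label{weitz}
d_Q^*d_Q+d_Qd_Q^*=\nabla^{Q*}\nabla^Q+1+\cR.
\end{align}
By gauge invariance $\cL$ annihilates the image of $d_Q$. Being symmetric, it therefore preserves $\ker d_Q^*$. There it agrees with the elliptic operator $\cL+d_Qd_Q^*$. The following spectral fact is known (see \cite{BN,ZHR}); we include a short proof.

\begin{lemma}\label{gap}
The spectrum of $\cL$ on $\ker d_Q^*$ lies in $(-\infty,-1]\cup[2,\infty)$. If $d_Qa=0$ and $d_Q^*a=0$, then $\langle\cL a,a\rangle\leq-\|a\|^2$.
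\end{lemma}
\begin{proof}
The second statement follows from \eqref{weitz}. For the first, split the complexified adjoint bundle into parallel line bundles, according to the eigenvalues of $\ad Q$. On a line bundle of degree $j$, the eigenvalues of $\nabla^{Q*}\nabla^Q$ on sections are
$$\tfrac12|j|+k(k+|j|+1),\qquad k=0,1,2,\ldots,$$
and the sections with $k=0$ are holomorphic or antiholomorphic \cite{WY}.

Let $a\neq0$ take values in such a line bundle, with $\cL a=\lambda a$ and $d_Q^*a=0$. Set $b=\ast d_Qa$. If $b=0$, then $\lambda\leq-1$. Otherwise apply $\ast d_Q$ to the eigenvalue equation. Since $d_Q\cR a=0$, this gives $\nabla^{Q*}\nabla^Qb=\lambda b$. A section $s$ with $k=0$ satisfies $\ast d_Qs=\pm i\,d_Qs$. So $\langle b,s\rangle$ is a multiple of $\langle a,d_Qs\rangle=0$. Hence $b$ has $k\geq1$, and $\lambda\geq2$.
\end{proof}

\begin{lemma}\label{meanvalue}
$\sup_{S^2}(|\dot B|+|\nabla^{B(t)}\dot B|)(t)\leq CD(t-1)^{1/2}+Ce^{-2t}$.
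\end{lemma}
\begin{proof}
We use Euclidean norms and coordinates. Let $E=\iota_\cX F$, where $\cX=r\p_r$. The Weitzenb\"ock formula gives $\nabla^*\nabla F_{ij}=-(d_AJ)_{ij}\pm2[F_{ik},F_{kj}]$, with a sign depending on conventions. Hence
$$\nabla^*\nabla E_j=-2J_j-\cX^i(d_AJ)_{ij}\pm2[E_k,F_{kj}]=O(r^{-2}|E|)+O(e^{-cr}),$$
for some $c>0$. Apply Lemma \ref{local}(a) to $|E|^2+r^{-6}$, and then Lemma \ref{local}(b) to $E$, on balls of radius proportional to $r$. We have $\dot B=\iota_\cX F_B$. The difference $E-\dot B$ is exponentially small, and so is the covariant derivative of $E^\fh-\dot B=\frac12\iota_\cX[W\wedge W]^\fh$. Passing to the norms of the cylinder gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\alpha(t):=\sup_{\tau\geq t}\|a(\tau)\|_{W^{1,2}}$, and recall that $\|a(t)\|_{C^0}\leq\varepsilon(t)$. Both $\alpha$ and $\varepsilon$ decrease to zero. Write $a=a_0+a_1$, with $a_0\in\ker d_Q^*$ and $a_1$ in the image of $d_Q$. The second equation in \eqref{cyl} gives $d_Q^*\dot a=O(|a||\dot a|)+f_0$. Integrating from $t$ to infinity, we get
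\begin{align}\label{exact}
\|a_1(t)\|_{W^{1,2}}\leq C\|d_Q^*a(t)\|\leq C\varepsilon(t)\alpha(t)+Ce^{-2t}.
\end{align}
We have $\grad\cE(A_Q+a)=\cL a+O(|a||\nabla^Qa|+|a|^2)$. The first equation in \eqref{cyl} therefore gives
$$\ddot a_0-\dot a_0-\cL a_0=h,\qquad\|h(t)\|\leq C\varepsilon(t)\alpha(t)+Ce^{-2t}.$$
Expand $a_0$ in eigenforms of $\cL$. The coefficient belonging to an eigenvalue $\lambda$ is a bounded solution of $\ddot c-\dot c-\lambda c=h_\lambda$. The characteristic roots are $s_\pm=\frac12\pm(\frac14+\lambda)^{1/2}$, and by Lemma \ref{gap} there are two cases.

For the finitely many $\lambda\leq-1$, both roots have real part $\frac12$. So
$$|c(t)|\leq C\int_t^\infty e^{(t-\tau)/2}|h_\lambda|d\tau.$$
For $\lambda\geq2$ we have $s_-\leq-1$ and $s_+\geq2$. The Dirichlet Green's function of $[t_0,\infty)$ is dominated by the Green's function of the line, so
$$|c(t)|\leq e^{t_0-t}|c(t_0)|+\frac1{\sqrt{1+4\lambda}}\Big(\int_{t_0}^te^{\tau-t}|h_\lambda|d\tau+\int_t^\infty e^{2(t-\tau)}|h_\lambda|d\tau\Big).$$
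Multiply by $(1+|\lambda|)^{1/2}$, take the $\ell^2$ norm, and add \eqref{exact}. For $t\geq t_0$, with $C$ independent of $t_0$, this gives
\begin{align}\label{iterate}
\|a(t)\|_{W^{1,2}}\leq Ce^{t_0-t}\alpha(t_0)+C\int_{t_0}^te^{\tau-t}\varepsilon\alpha\,d\tau+C\varepsilon(t)\alpha(t)+Ce^{-t}.
\end{align}
In particular, $\alpha(t_0+\ell)\leq C(e^{-\ell}+\varepsilon(t_0))\alpha(t_0)+Ce^{-t_0}$. Fix $\ell$ so large that the coefficient of $\alpha(t_0)$ is at most $e^{-3\ell/4}$ for all large $t_0$. Iterating gives $\alpha(t)=O(e^{-3t/4})$.

Since $A_Q$ is critical and $\cE(A_Q)=\cE_\infty$, \eqref{D} gives $D(t)\leq C\alpha(t)^2+Ce^{-2t}$. By Lemma \ref{meanvalue},
\begin{align}\label{final}
\sup_{S^2}(|\dot a|+|\nabla^{B(t)}\dot a|)(t)\leq C\alpha(t-1)+Ce^{-t}.
\end{align}
Thus $\varepsilon(t)=O(e^{-3t/4})$ and $\varepsilon\alpha=O(e^{-3t/2})$. Now \eqref{iterate}, with $t_0$ fixed, gives $\alpha(t)=O(e^{-t})$, and so the left side of \eqref{final} is $O(e^{-t})$. Integrating $\dot a$ and $\p_tF_{B(t)}=d_{B(t)}\dot a$ from $t$ to infinity, we find that $a$, $\dot a$, and $F_{B(t)}-F_{A_Q}$ are uniformly $O(e^{-t})$ on $S^2$. In Euclidean norms these are the claimed estimates, since $A-B$ and $F-F_B$ decay exponentially.
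\end{proof}

\begin{proof}[Proof of Corollary \ref{BNC}]
We use the variations of \cite{BN,Col}. Suppose that $\ad Q$ has an eigenvalue $ij$ on $\fh\otimes\IC$ with $|j|\geq2$. The complexified adjoint bundle of $P_\infty$ then has a parallel line subbundle of degree $|j|$. Its product with the canonical bundle of $S^2$ has nonnegative degree, and so has a nonzero holomorphic section. The real part $a_0$ of this section is a nonzero $\fh$-valued one-form with $d_Qa_0=0$ and $d_Q^*a_0=0$.

Keep $\Phi$ fixed, and vary $A$ by $\hat a=\chi(t-t_0)e^{t/2}a_0$, where $\chi$ has compact support. The second variation of the energy is
$$\int\big(|d_A\hat a|^2+\langle F,[\hat a\wedge\hat a]\rangle+|\hat a\Phi|^2\big)dv.$$
Since $\hat av=0$, the last term is exponentially small. By Theorem \ref{thmB} and Lemma \ref{gap}, as $t_0\to\infty$ the second variation converges to
$$\int\big((\dot\chi+\tfrac12\chi)^2\|a_0\|^2+\chi^2\langle\cL a_0,a_0\rangle\big)dt\leq\|a_0\|^2\int\big(\dot\chi^2-\tfrac34\chi^2\big)dt.$$
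This is negative for a slowly varying $\chi$. Widely separated values of $t_0$ then give infinitely many negative directions with disjoint supports, so the Morse index is infinite.
\end{proof}

\end{document}
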